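\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\B}{\mathbb B}
\newcommand{\Hc}{\mathcal H}\newcommand{\Uc}{\mathcal U}\newcommand{\eps}{\varepsilon}
\newcommand{\Lf}{\mathbf L}\newcommand{\Sf}{\mathbf S}\newcommand{\Gf}{\mathbf G}
\newcommand{\Pf}{\mathbf P}\newcommand{\Qf}{\mathbf Q}\newcommand{\I}{\mathbf I}
\newcommand{\Rf}{\mathbf R}\newcommand{\Ef}{\mathbf E}\newcommand{\Af}{\mathbf A}
\newcommand{\Bf}{\mathbf B}\newcommand{\Yf}{\mathbf Y}\newcommand{\Uf}{\mathbf U}
\newcommand{\Ff}{\mathbf F}\newcommand{\Hf}{\mathbf H}\newcommand{\Wf}{\mathbf W}
\newcommand{\Zf}{\mathbf Z}\newcommand{\Kf}{\mathbf K}
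\newcommand{\ff}{\mathbf f}\newcommand{\gf}{\mathbf g}\newcommand{\hf}{\mathbf h}
\newcommand{\uf}{\mathbf u}\newcommand{\vf}{\mathbf v}\newcommand{\wf}{\mathbf w}
\newcommand{\nf}{\mathbf n}
\renewcommand{\Re}{\operatorname{Re}}\newcommand{\rg}{\operatorname{rg}}

\title[Strichartz estimates and blowup stability without symmetry]{On Strichartz estimates and optimal blowup stability of wave equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Strichartz estimates in similarity variables for wave equations with self-similar potentials. They require no symmetry and hold in all dimensions $d\geq2$, at every regularity $s\in\R$, and for all wave admissible exponents. For smooth potentials we show that they hold on a closed subspace of finite codimension if and only if no eigenvalue on the imaginary axis has a smooth eigenfunction. We apply this to the ODE blowup for all energy critical and supercritical integer powers. Under nonradial perturbations in the critical Sobolev space, this blowup is stable outside a set of points of small Hausdorff content, but stability at a prescribed point is false. In the critical Besov space with summation index one, it is stable at every point.
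\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the estimates that govern self-similar blowup at the scaling critical regularity. The model problem is
\begin{equation}\label{eq:nlw}
(\partial_t^2-\Delta_x)u=u^m,
\end{equation}
where $x\in\R^d$, $d\geq3$, and $m\geq\frac{d+2}{d-2}$ is an integer. Write $u[t]=(u(t,.),\partial_tu(t,.))$ and $\kappa=\frac2{m-1}$. The scaling symmetry of \eqref{eq:nlw} preserves the $\dot H^s\times\dot H^{s-1}$ norm of $u[0]$ for $s=\frac d2-\kappa\geq1$, and the equation is locally well-posed at this regularity \cite{LS}. Its simplest singular solution is the ODE blowup
\[
u^T(t)=c\,(T-t)^{-\kappa},\qquad c=(\kappa(\kappa+1))^{\frac1{m-1}}.
\]
One studies nearby solutions in a cone $\Gamma_{T,x_0}=\{(t,x):0\leq t<T,\ |x-x_0|<T-t\}$ through the similarity variables
\begin{equation}\label{eq:sim}
\Psi(\tau,\xi)=\big(\varrho^{\kappa}u,\ \varrho^{\kappa+1}\partial_tu\big)(T-\varrho,\,x_0+\varrho\xi),\qquad\varrho=Te^{-\tau}.
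\end{equation}
Here $\tau\in\R_+=[0,\infty)$ and $\xi$ lies in the open unit ball $\B\subset\R^d$. Linearising at a self-similar solution leads to $\partial_\tau\Phi=\widehat\Lf\Phi$, where $\widehat\Lf=\Lf_0+\Lf'$ and
\begin{equation}\label{eq:L}
\Lf_0\ff=\begin{pmatrix}-\xi\cdot\nabla f_1-\kappa f_1+f_2\\ \Delta f_1-\xi\cdot\nabla f_2-(\kappa+1)f_2\end{pmatrix},\qquad
\Lf'\ff=\begin{pmatrix}0\\Vf_1\end{pmatrix}.
\end{equation}
Wallauch \cite{Wal24} studied Strichartz estimates for this evolution with radial data and smooth radial $V$, for $d\geq3$, $1\leq s<\frac d2$, and $\lceil s\rceil\leq\frac d2$. We remove these restrictions and determine exactly when the estimates are true.

In the linear theory, $d\geq2$ and $s\in\R$ are arbitrary and $\kappa:=\frac d2-s$. Let $H^{r,q}(\R^d)=\langle\nabla\rangle^{-r}L^q(\R^d)$, let $H^{r,q}(\B)$ be the space of restrictions, and set
\[
\Hc^{r,q}=H^{r,q}(\B)\times H^{r-1,q}(\B),\qquad\Hc^r=\Hc^{r,2}.
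\]
The analogous spaces on $\R^d$ are $\Hc^{r,q}(\R^d)$ and, in the homogeneous case, $\dot\Hc^{r,q}$. A pair $(p,q)\in[2,\infty]\times[2,\infty)$ is \emph{admissible} if
\[
\frac1p+\frac{d-1}{2q}\leq\frac{d-1}4,\qquad\text{and we then write}\qquad\gamma=\frac d2-\frac dq-\frac1p.
\]
For a second pair $(\tilde p,\tilde q)$ we write $\tilde\gamma$, and primes denote conjugate exponents. The potential $V\in L^1(\B)$ may be complex valued. We only assume that, for some $\eps>0$,
\begin{equation}\label{eq:V}
\|Vg\|_{H^{s-1+\eps}(\B)}\lesssim\|g\|_{H^{s-\eps}(\B)}\qquad\text{for all }g\in C^\infty(\overline\B).
\end{equation}
For example, this holds if $V\in C^\alpha(\overline\B)$ with $\alpha>\max\{0,s-1,-s\}$.

We equip $\widehat\Lf$ with the domain $C^\infty(\overline\B)^2$. As shown in Section \ref{sec:semi}, it is closable in $\Hc^s$ and in $\Hc^{s+\eps}$, and its closure $\Lf$ generates a semigroup $\Sf$. A \emph{mode} is an eigenvalue $\lambda$ of $\Lf$ in $\Hc^{s+\eps}$ with $\Re\lambda\geq0$. It is \emph{unstable} if $\Re\lambda>0$ and \emph{neutral} if $\Re\lambda=0$. There are finitely many modes, they have finite algebraic multiplicity, and they do not depend on $\eps$. If $V$ is smooth, so are their generalised eigenfunctions. We denote by $\Pf$ the Riesz projection of the unstable modes, which is bounded on $\Hc^s$, and by $\Uc$ the sum of the generalised eigenspaces of the neutral modes.

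\begin{thm}\label{thm:main}
Let $d\geq2$, $s\in\R$, and assume \eqref{eq:V}. Let $(p,q)$ and $(\tilde p,\tilde q)$ be admissible. For $\ff\in\Hc^s$ and $\hf\in L^1_{\rm loc}(\R_+,\Hc^s)$ put
\[
\Phi(\tau)=\Sf(\tau)\ff+\int_0^\tau\Sf(\tau-\sigma)\hf(\sigma)\,d\sigma,\qquad
\mathcal D=\|\ff\|_{\Hc^s}+\|\hf\|_{L^{\tilde p'}(\R_+)\Hc^{s+\tilde\gamma,\tilde q'}}.
\]
\begin{enumerate}
\item[(i)] If there is no neutral mode, then
\[
\|(\I-\Pf)\Phi\|_{L^p(\R_+)\Hc^{s-\gamma,q}}\lesssim\mathcal D.
\]
\item[(ii)] In general, there is a locally absolutely continuous $\nf:\R_+\to\Uc$, independent of the two pairs, such that
\[
\|(\I-\Pf)\Phi-\nf\|_{L^p(\R_+)\Hc^{s-\gamma,q}}+\|\nf(0)\|_{\Hc^s}+\|\partial_\tau\nf-\Lf\nf\|_{(L^2+L^{\tilde p'})(\R_+)\Hc^s}\lesssim\mathcal D.
\]
\item[(iii)] Suppose that $V\in C^\infty(\overline\B)$ and that there is a neutral mode. Then
\begin{equation}\label{eq:false}
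\|[\Sf(\tau)\ff]_1\|_{L^p_\tau(\R_+)H^{s-\gamma,q}(\B)}\lesssim\|\ff\|_{\Hc^s}
\end{equation}
fails on every closed subspace of $\Hc^s$ of finite codimension. Moreover, for large $\tau$ we have $\|\Sf(\tau)(\I-\Pf)\|_{\Hc^s\to\Hc^s}\gtrsim\sqrt\tau$. This is the exact order of growth if all neutral modes are semisimple.
\end{enumerate}
\end{thm}

We add some comments on this result.
\begin{itemize}
\item The pair $(\infty,2)$ gives the norm $L^\infty\Hc^s$ on the left and $L^1\Hc^s$ on the right. The Keel--Tao endpoint is included on both sides.
\item Admissibility means $\gamma\geq\frac{d+1}{(d-1)p}$, while the exponents in \cite[Theorem 1.1]{Wal24} satisfy $\gamma\geq\frac2p$. So all of them with $q<\infty$ are covered. The radial estimates with $q=\infty$ follow from the same proof, see Remark \ref{rem:radial}.
\item Theorem 1.1 of \cite{Wal24} is stated for every smooth radial potential, including those with neutral modes. These have to be excluded. The constant potential $V=\kappa(\kappa+1)$ is a counterexample in the radial class, see Remark \ref{rem:counter}. The application to the quintic equation in \cite{Wal24} involves no radial neutral mode and is not affected.
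\end{itemize}

We return to \eqref{eq:nlw}. The Lorentz boosts of $u^T$ correspond to the static solutions
\[
\Psi_a=\Big(\psi_a,\frac{\kappa\psi_a}{1+a\cdot\xi}\Big),\qquad\psi_a(\xi)=\frac{c\,(1-|a|^2)^{\kappa/2}}{(1+a\cdot\xi)^{\kappa}},\qquad a\in\R^d,\ |a|<1.
\]
They produce the neutral mode $0$. Thus the nonradial problem falls under part (iii), and the radial stability argument cannot be carried over.

Consider real data $u[0]=u^1[0]+\vf$ with $\vf\in\Hc^s(\R^d)$. Let $T(x_0)$ be the supremum of all $T$ for which a solution exists in $\Gamma_{T,x_0}$ (see Definition \ref{def:sol}), and define $\Psi$ by \eqref{eq:sim} with $T=T(x_0)$. We call $x_0$ \emph{$\delta$-stable} if $|T(x_0)-1|\leq\delta$ and there is an $a$ with $|a|\leq\delta$ such that
\[
\sup_{\tau\geq0}\|\Psi(\tau)-\Psi_a\|_{\Hc^s}\leq\delta,\qquad\lim_{\tau\to\infty}\|\Psi(\tau)-\Psi_a\|_{\Hc^s}=0.
\]
Let $\Delta_j$, $j\geq0$, be the inhomogeneous Littlewood--Paley projections. The norm of $\mathcal B^s_r=B^s_{2,r}\times B^{s-1}_{2,r}(\R^d)$ is the $\ell^r$ norm of the sequence $\|\Delta_j\vf\|_{\Hc^s(\R^d)}$. Finally, put $m_*=\frac{(d+1)(m-1)}2$.

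\begin{thm}\label{thm:stab}
Let $d\geq3$, let $m\geq\frac{d+2}{d-2}$ be an integer, and let $s=\frac d2-\frac2{m-1}$. For every $\alpha>0$ there are $\delta_0,M>0$ such that the following statements hold whenever $0<\delta\leq\delta_0$ and $\|\vf\|_{\Hc^s(\R^d)}\leq\delta/M$.
\begin{enumerate}
\item[(i)] There are countably many balls, with radii $r_i$ satisfying
\[
\sum_ir_i^\alpha\leq\big(M\delta^{-1}\|\vf\|_{\Hc^s(\R^d)}\big)^{m_*},
\]
outside of which every $x_0\in\R^d$ is $\delta$-stable. At these points we also have
\begin{equation}\label{eq:nlstr}
\|\Psi-\Psi_a\|_{L^p(\R_+)\Hc^{s-\gamma,q}}\lesssim_{p,q}\delta\qquad\text{for all admissible }(p,q).
\end{equation}
\item[(ii)] If $\vf$ is even, then $x_0=0$ is $\delta$-stable with $a=0$, and \eqref{eq:nlstr} holds.
\item[(iii)] If $\|\vf\|_{\mathcal B^s_1}\leq\delta/M$, then every $x_0\in\R^d$ is $\delta$-stable.
\end{enumerate}
\end{thm}

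The exceptional set in (i) cannot be removed, and the index $1$ in (iii) cannot be raised.

\begin{thm}\label{thm:instab}
Let $d,m,s$ be as in Theorem \ref{thm:stab}. There are $\delta_*>0$ and real Schwartz perturbations $\vf_N$ with the following properties. They tend to $0$ in $\mathcal B^s_r$ for every $r>1$, in particular in $\Hc^s(\R^d)$. The corresponding solutions have $T(0)=1$, and at $x_0=0$ they satisfy $\Psi(\tau)\to\Psi_{a^{(N)}}$ in $\Hc^s$, where $|a^{(N)}|\geq\delta_*$.
\end{thm}

\begin{itemize}
\item If $\vf$ is small enough in terms of $\delta$ and $R$, then part (i) with $\alpha=d$ yields $\delta$-stable points in every ball of radius $R$. By finite speed of propagation, it also applies to perturbations that are only given on a ball of radius larger than $1$.
\item Part (ii) extends the radial quintic result \cite[Theorem 1.2]{Wal24} to even data and to all integer powers in our range. We do not treat non-integer powers, and we do not describe the solution at the exceptional points.
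\item Strichartz estimates in similarity variables originate with Donninger \cite{Don17}, who treated $d=3$ and $s=1$. Other dimensions and regularities followed in \cite{DR,Wal22,DW1,DW2,Wal24}. Sanwal, Sch\"orkhuber, and Wallauch \cite{SSW} recently obtained estimates in forward similarity variables for $d=6$ and $s=2$, assuming the absence of a threshold resonance. All of these works are radial and construct the resolvent by ODE methods.
\end{itemize}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
We do not construct the resolvent. In similarity variables, a free wave of initial frequency $2^k$ has frequency $2^ke^{-\tau}$ at time $\tau$. We follow it until this frequency has dropped to one and then discard it. The resulting approximate solution satisfies the free Strichartz estimates. It also lies in $L^2(\R_+)\Hc^{s-\eps}$, because the weaker norm only sees each frequency for a time of order one. The potential gains regularity, so the error lies in $L^2(\R_+)\Hc^{s+\eps}$. In $\Hc^{s+\eps}$ the semigroup decays exponentially up to finitely many modes, and (i) and (ii) follow. For (iii) we show that the projection onto a neutral mode is never bounded on $\Hc^s$. Otherwise an adjoint eigenfunction would vanish to infinite order on $\partial\B$, which a Carleman estimate rules out.

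\subsection{Related results}
The derivation of Strichartz estimates from an $L^2$ smoothing bound and Duhamel's formula is modelled on \cite{RS,BPST}. The spectral gap above the critical regularity is also used in \cite{DW2,Wal24} and, for the Schr\"odinger equation, by Z.~Li \cite{Li}, who points out the eigenvalue that Lorentz symmetry creates for nonradial waves. Nonradial stability of the ODE blowup is known above the critical regularity. We refer to Merle and Zaag \cite{MZ} for subconformal powers, to Donninger and Sch\"orkhuber \cite{DS} for $d=3$, and to Ostermann \cite{Ost} for all dimensions and powers. Kadar and W.~Li \cite{KL} control the whole blowup surface at high regularity, and Donninger and Moscatelli \cite{DM} treat wave maps without symmetry. In Section \ref{sec:stab} we split off a rough wave and solve for a smoother remainder, as Bringmann \cite{Bri} does for random radial perturbations. We also use frequency envelopes in the sense of Tao \cite{Tao}.

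\section{Similarity coordinates and semigroup theory}\label{sec:semi}
We start from the free Strichartz estimates \cite{GV,KT}. If $\partial_tu_1=u_2+g_1$ and $\partial_tu_2=\Delta u_1+g_2$ on $[0,T)\times\R^d$, then
\begin{equation}\label{eq:free}
\|\uf\|_{L^p\dot\Hc^{r-\gamma,q}}\lesssim\|\uf(0)\|_{\dot\Hc^r}+\|\gf\|_{L^{\tilde p'}\dot\Hc^{r+\tilde\gamma,\tilde q'}}
\end{equation}
for all $r\in\R$ and all admissible pairs. For $T\leq2$ the same holds with inhomogeneous norms, since low frequencies are controlled by the energy estimate and Bernstein's inequality.

Let $\Gf(\tau)\Ff$, $\tau\in\R$, be the transform \eqref{eq:sim} of the free wave with data $\Ff$, where $(T,x_0)=(1,0)$ and $\xi$ ranges over all of $\R^d$. Then $\Gf$ is a strongly continuous group on each $\Hc^r(\R^d)$. It preserves Schwartz functions, on which $\partial_\tau\Gf=\Lf_0\Gf$. It moves the frequency $\eta$ to $e^{-\tau}\eta$, and conservation of energy gives
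\begin{equation}\label{eq:G}
\|\Gf(\tau)\Ff\|_{\dot\Hc^r}=e^{(s-r)\tau}\|\Ff\|_{\dot\Hc^r}.
\end{equation}
Fix a smooth radial $\chi$ with $\chi(\eta)=0$ for $|\eta|\leq1$ and $\chi(\eta)=1$ for $|\eta|\geq2$. Let $\Pi$ and $\Pi_1$ be the Fourier multipliers with symbols $\chi$ and $\eta\cdot\nabla\chi$. Then $\Pi\Lf_0=\Lf_0\Pi-\Pi_1$.

Let $\Rf$ be the restriction to $\B$. Let $\Ef$ be an extension operator that is bounded on all $H^{r,q}$ with $r\in\R$ and $1<q<\infty$, see \cite{Ry}. By finite speed of propagation, $\Rf\Gf(\tau)\Ff$ depends only on $\Rf\Ff$ when $\tau\geq0$. Hence $\Sf_0(\tau)=\Rf\Gf(\tau)\Ef$ is a strongly continuous semigroup on every $\Hc^r$. The subspace $C^\infty(\overline\B)^2$ is dense and invariant, so it is a core for the generator, which acts on it as $\Lf_0$.

We call $r$ \emph{permitted} if $|r-s|\leq\eps$. If $V$ is smooth, we permit all $r\in\R$. By \eqref{eq:V}, $\Lf'$ maps $\Hc^{s-\eps}$ to $\Hc^{s+\eps}$. For smooth $V$ it maps $\Hc^{r-1}$ to $\Hc^r$. Thus $\Lf'$ is compact on $\Hc^r$ for every permitted $r$.

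\begin{lem}\label{lem:spec}
Let $r$ be permitted. Then $\widehat\Lf$ is closable in $\Hc^r$, and its closure generates a strongly continuous semigroup $\Sf$. For $w>s-r$, the spectrum in $\{\Re\lambda\geq w\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the kernel of their Riesz projection, $\Sf(\tau)=O(e^{w'\tau})$ for some $w'<w$. If $r'>r$ is also permitted, then these eigenvalues and their generalised eigenspaces are the same in $\Hc^{r'}$ as in $\Hc^r$.
\end{lem}
\begin{proof}
The first claim is the bounded perturbation theorem. The Dyson series shows that the semigroups on $\Hc^r$ and $\Hc^{r'}$ agree on the smaller space. Next, write
\[
\Sf_0(\tau)=\Rf\Pi\Gf(\tau)\Ef+\Rf(1-\Pi)\Gf(\tau)\Ef.
\]
The second term is compact. The first only involves frequencies $\geq1$, so it has norm $O(e^{(s-r)\tau})$ by \eqref{eq:G}. Therefore the essential growth bound of $\Sf_0$ is at most $s-r$. A compact perturbation of the generator does not change this bound, and the stated spectral decomposition holds for every $w$ above it \cite[IV.2.11, IV.2.12, V.3.1]{EN}.

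The two resolvents agree on $\Hc^{r'}$ for large $\Re\lambda$, and hence, as meromorphic functions, for $\Re\lambda>s-r$. So the Riesz projections agree on the dense subspace $\Hc^{r'}$. As they have finite rank, their ranges coincide.
\end{proof}

This proves the assertions about modes made in the introduction. We now decrease $\eps$ so that $\eps<\frac12$ and every unstable mode has $\Re\lambda>\eps$. Then $\Pf$ is bounded on $\Hc^{s-\eps}$. Let $\Qf$ be the Riesz projection of $\Hc^{s+\eps}$ onto $\Uc$ and set $\Pf_-=\I-\Pf-\Qf$. For some $\omega>0$ we have
\begin{equation}\label{eq:decay}
\|\Sf(\tau)\Pf_-\ff\|_{\Hc^{s+\eps}}\lesssim e^{-\omega\tau}\|\ff\|_{\Hc^{s+\eps}}.
\end{equation}
Throughout, $I_n=[n,n+1]$, and evolution equations are understood in Duhamel form.

\begin{lem}\label{lem:local}
Let $r$ be permitted and $(p,q)$ admissible. If $\partial_\tau\Phi=\Lf\Phi+\hf$ on $I_n$, then
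\[
\|\Phi\|_{L^p(I_n)\Hc^{r-\gamma,q}}\lesssim\|\Phi(n)\|_{\Hc^r}+\|\hf\|_{L^1(I_n)\Hc^r}.
\]
Moreover, $\rg\Pf+\Uc\subset\Hc^{s-\gamma,q}$.
\end{lem}
\begin{proof}
For $V=0$ and $\hf=0$ this is the inhomogeneous-norm version of \eqref{eq:free}, since dilations by factors in $[e^{-1},1]$ are uniformly bounded. Minkowski's inequality adds the forcing. For general $V$ we regard $\Lf'\Phi\in L^\infty(I_n)\Hc^r$ as part of the forcing. If $\gf\in\rg\Pf+\Uc$, it follows that $\Sf(\tau)\gf\in(\rg\Pf+\Uc)\cap\Hc^{s-\gamma,q}$ for almost every $\tau$. This space is finite dimensional, so we may let $\tau\to0$.
\end{proof}

We also need the modes of three constant potentials. The last case is well known, see \cite{DS,Ost}.

\begin{lem}\label{lem:const}
Let $\kappa>0$.
\begin{enumerate}
\item[(a)] For $V=0$ there is no mode.
\item[(b)] For $V=\kappa(\kappa+1)$ the only mode is $0$. Its generalised eigenspace is spanned by $(1,\kappa)$.
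\item[(c)] For $V=(\kappa+1)(\kappa+2)$ the modes are $1$ and $0$. Their generalised eigenspaces are spanned by the eigenfunctions $\gf_*=(1,\kappa+1)$ and $\xi_1\gf_*,\dots,\xi_d\gf_*$, respectively.
\end{enumerate}
\end{lem}
\begin{proof}
For constant $V$ we have $\partial_j\widehat\Lf=(\widehat\Lf-1)\partial_j$. If $\gf$ is smooth and $(\lambda-\Lf)^k\gf=0$, then $(\lambda+|\alpha|-\Lf)^k\partial^\alpha\gf=0$ for every multi-index $\alpha$. For large $|\alpha|$ the number $\lambda+|\alpha|$ is in the resolvent set, so $\gf$ is a polynomial. On polynomials, $\Lf$ is block triangular with respect to the degree. Each monomial of degree $n$ contributes the diagonal block
\[
\begin{pmatrix}-n-\kappa&1\\V&-n-\kappa-1\end{pmatrix}.
\]
For $V=\nu(\nu+1)$ its eigenvalues are $\nu-\kappa-n$ and $-\nu-1-\kappa-n$. Taking $\nu=0,\kappa,\kappa+1$ gives the modes and their algebraic multiplicities. The listed eigenfunctions are verified by substitution.
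\end{proof}

\section{Analysis of the adjoint spectral equation}
In this section $V\in C^\infty(\overline\B)$. Our first lemma is an instance of unique continuation from infinity on hyperbolic space, which goes back to Mazzeo \cite{Maz}. We include a direct proof.

\begin{lem}\label{lem:uc}
Let $\nu\in\C$. Suppose that $\varphi\in C^\infty(\R^d)$ is supported in $\overline\B$ and satisfies
\begin{equation}\label{eq:adj}
(\nu-1-\xi\cdot\nabla)(\nu-\xi\cdot\nabla)\varphi=(\Delta+V)\varphi\quad\text{in }\B.
\end{equation}
Then $\varphi=0$.
\end{lem}
\begin{proof}
The function $w=t^\nu\varphi(x/t)$ solves $(\partial_t^2-\Delta)w=t^{-2}V(x/t)w$ for $|x|<t$. In the coordinates $t=\varrho\cosh r$, $x=\varrho\,\theta\sinh r$, with $\theta\in\mathbb S^{d-1}$, we have $w=\varrho^\nu y(r,\theta)$ and
\[
\partial_r^2y+(d-1)\coth r\,\partial_ry-Hy=\Big(\nu(\nu+d-1)-\frac{V(\theta\tanh r)}{\cosh^2r}\Big)y,\qquad H=\frac{-\Delta_{\mathbb S^{d-1}}}{\sinh^2r}.
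\]
So $Y=(\sinh r)^{\frac{d-1}2}y$ satisfies $|(\partial_r^2-H)Y|\lesssim_{r_1}|Y|$ on $r\geq r_1$, for every $r_1>0$. Since $\varphi$ vanishes to infinite order on $\partial\B$, the function $Y$ and its derivatives decay faster than any exponential as $r\to\infty$.

Let $U$ have this decay and vanish near $r=0$. For $N\geq2$ put $D=\partial_r^2+N^2-H$, so that $e^{Nr}(\partial_r^2-H)e^{-Nr}=D-2N\partial_r$. We have $H\geq0$ and $H'=-2\coth r\,H\leq-2H$. In $L^2(dr\,d\theta)$, integration by parts gives
\[
-\Re\langle DU,\partial_rU\rangle=-\tfrac12\langle H'U,U\rangle\geq\langle HU,U\rangle.
\]
Consequently,
\begin{align*}
\|(D-2N\partial_r)U\|^2&\geq\|DU\|^2+4N\big(\|\partial_rU\|^2+\langle HU,U\rangle\big)\\
&=\|DU\|^2+4N^3\|U\|^2-4N\Re\langle DU,U\rangle\geq4(N^3-N^2)\|U\|^2.
\end{align*}
Take $U=e^{Nr}\chi_1Y$, where $\chi_1(r)$ is smooth, vanishes for $r\leq r_1$, and equals $1$ for $r\geq2r_1$. We obtain $N^{3/2}\|U\|\lesssim\|U\|+e^{2r_1N}$. Letting $N\to\infty$ shows that $Y=0$ for $r>2r_1$. Since $r_1$ was arbitrary, $\varphi=0$.
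\end{proof}

Let $\mathcal T$ be the space of pairs $\Ff$ with $\widehat\Ff\in C_c^\infty(\{|\eta|>1\})^2$. For such $\Ff$ and $\tau\geq0$, the data $\Gf(-\tau)\Ff$ have frequency $\simeq e^\tau$ and are bounded in $\Hc^s(\R^d)$. We show that some of them excite a given neutral mode by an amount that does not decay with $\tau$.

\begin{prop}\label{prop:adj}
Let $\Re\lambda=0$, and let $\ell\neq0$ be a bounded linear functional on $\Hc^{s+\eps}$ with $\ell(\Lf\gf)=\lambda\ell(\gf)$ for all smooth $\gf$. Then
\[
\ell_\infty(\Ff)=\lim_{\tau\to\infty}e^{\lambda\tau}\ell(\Rf\Gf(-\tau)\Ff)
\]
exists for all $\Ff\in\mathcal T$, and it is nonzero for some $\Ff\in\mathcal T$.
\end{prop}
\begin{proof}
For $\Ff\in\mathcal T$ we have
\[
\partial_\tau\big[e^{\lambda\tau}\ell(\Rf\Gf(-\tau)\Ff)\big]=e^{\lambda\tau}\ell\big((\lambda-\Lf_0)\Rf\Gf(-\tau)\Ff\big)=e^{\lambda\tau}\ell(\Lf'\Rf\Gf(-\tau)\Ff).
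\]
Suppose that $\ell$ is bounded in the norm of $\Hc^r$, where $r\leq s+\eps$. By \eqref{eq:G}, the right side is $O(e^{(r-1-s)\tau}\|\Ff\|_{\Hc^{r-1}(\R^d)})$, which is integrable on $\R_+$. In particular the limit exists.

Assume that $\ell_\infty=0$. Integrating gives $|\ell(\Rf\Ff)|\lesssim\|\Ff\|_{\Hc^{r-1}(\R^d)}$ on $\mathcal T$. By approximation, this extends to $\Pi\Ff$ for every $\Ff\in\Hc^{s+\eps}(\R^d)$. It is trivial for $(1-\Pi)\Ff$. Hence $\ell$ is bounded in the norm of $\Hc^{r-1}$, and by induction in the norm of every $\Hc^r$. It follows that
\[
\ell(\Rf\Ff)=\int_{\R^d}(\varphi_1F_1+\varphi_2F_2)\,d\xi
\]
with $\varphi_1,\varphi_2\in C^\infty(\R^d)$ supported in $\overline\B$. With $\nu=\lambda+\kappa+1-d$, the identity $\ell\Lf=\lambda\ell$ becomes
\[
\varphi_1=(\nu-\xi\cdot\nabla)\varphi_2,\qquad(\nu-1-\xi\cdot\nabla)\varphi_1=(\Delta+V)\varphi_2.
\]
Lemma \ref{lem:uc} now yields $\ell=0$, a contradiction.
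\end{proof}

\section{Strichartz estimates}
The next lemma supplies the approximate solution. Its time norms are taken over $\R_+$ and its space norms over $\R^d$.

\begin{lem}\label{lem:high}
Let $\Uf(\tau)=\Gf(\tau)\Pi\Ff+\int_0^\tau\Gf(\tau-\sigma)\Pi\Hf(\sigma)\,d\sigma$. For admissible pairs,
\[
\|\Pi\Uf\|_{L^p\Hc^{s-\gamma,q}}+\|\Pi\Uf\|_{L^2\Hc^{s-\eps}}+\|\Pi_1\Uf\|_{L^2\Hc^{s+\eps}}\lesssim\|\Ff\|_{\Hc^s}+\|\Hf\|_{L^{\tilde p'}\Hc^{s+\tilde\gamma,\tilde q'}}.
\]
\end{lem}
\begin{proof}
Call the right side $\mathcal D_0$. With $\varrho=e^{-\tau}$, define $\uf$ and $\gf$ on $[0,1)\times\R^d$ by
\[
\Uf(\tau,\xi)=(\varrho^\kappa u_1,\varrho^{\kappa+1}u_2)(1-\varrho,\varrho\xi),\qquad
\Pi\Hf(\tau,\xi)=(\varrho^{\kappa+1}g_1,\varrho^{\kappa+2}g_2)(1-\varrho,\varrho\xi).
\]
Then $\uf$ solves the system in \eqref{eq:free}, $\uf(0)=\Pi\Ff$, and all frequencies of $\uf$ are $\geq1$. Since $\kappa+s=\frac d2$,
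\[
\|\Uf(\tau)\|_{\dot\Hc^{s-\gamma,q}}=\varrho^{\frac1p}\|\uf(1-\varrho)\|_{\dot\Hc^{s-\gamma,q}},\qquad
\|\Pi\Hf(\tau)\|_{\dot\Hc^{s+\tilde\gamma,\tilde q'}}=\varrho^{\frac1{\tilde p'}}\|\gf(1-\varrho)\|_{\dot\Hc^{s+\tilde\gamma,\tilde q'}}.
\]
As $dt=\varrho\,d\tau$, the corresponding spacetime norms are equal. On the range of $\Pi$, homogeneous and inhomogeneous norms are equivalent by Mikhlin's theorem. Thus \eqref{eq:free} bounds the first term.

Put $c_k=\sup_{0\leq t<1}\|\Delta_k\uf(t)\|_{\dot\Hc^s}$. We apply \eqref{eq:free} to $\Delta_k\uf$ with $(p,q)=(\infty,2)$ and sum the squares. Because $\tilde p'\leq2$ and $1<\tilde q'\leq2$, the inequalities of Minkowski and Littlewood--Paley give $\sum_kc_k^2\lesssim\mathcal D_0^2$. The transformation from $\uf$ to $\Uf$ preserves the $\dot\Hc^s$ norm and multiplies frequencies by $e^{-\tau}$. Hence
\[
\|\Pi\Uf(\tau)\|_{\Hc^{s-\eps}}^2+\|\Pi_1\Uf(\tau)\|_{\Hc^{s+\eps}}^2\lesssim\sum_{k:\,2^{k+1}\geq e^\tau}(2^{-k}e^{\tau})^{2\eps}c_k^2.
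\]
The integral of the right side over $\R_+$ is $\lesssim\eps^{-1}\sum_kc_k^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is the case $\Uc=\{0\}$ of part (ii), so we begin with (ii). Let $\Ff=\Ef\ff$ and $\Hf=\Ef\hf$, and let $\Uf$ be as in Lemma \ref{lem:high}. Set
\[
\Af=\Rf\Pi\Uf,\qquad\Bf=\Lf'\Af+\Rf\Pi_1\Uf+\Rf(1-\Pi^2)\Hf.
\]
We claim that $\Phi=\Af+\Yf$, where
\begin{equation}\label{eq:Y}
\Yf(\tau)=\Sf(\tau)\Rf(1-\Pi^2)\Ff+\int_0^\tau\Sf(\tau-\sigma)\Bf(\sigma)\,d\sigma.
\end{equation}
If $\Ff$ and $\Hf$ are test functions, the identity $\Pi\Lf_0=\Lf_0\Pi-\Pi_1$ gives $\partial_\tau\Af=\Lf\Af+\Rf\Hf-\Bf$ and $\Af(0)=\Rf\Pi^2\Ff$. This proves the claim for the data $\Rf\Ff$ and $\Rf\Hf$. The general case follows by density in $\Hc^s(\R^d)$ and $L^1_{\rm loc}\Hc^s(\R^d)$.

By Lemma \ref{lem:high} and \eqref{eq:V}, the first two terms of $\Bf$ are $O(\mathcal D)$ in $L^2\Hc^{s+\eps}$. By Bernstein's inequality, the third is $O(\mathcal D)$ in $L^{\tilde p'}\Hc^{s+\eps}$, and $\|\Yf(0)\|_{\Hc^{s+\eps}}\lesssim\mathcal D$. In particular, the sequence $B_n=\|\Bf\|_{L^1(I_n)\Hc^{s+\eps}}$ is $O(\mathcal D)$ in $\ell^2$, and $\Yf$ is continuous in $\Hc^{s+\eps}$.

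Define $\nf=\Qf\Yf$. Then $\partial_\tau\nf-\Lf\nf=\Qf\Bf$, which gives the bounds on $\nf$. Moreover,
\[
(\I-\Pf)\Phi-\nf=\Af-\Pf\Af+\Pf_-\Yf.
\]
We bound these three terms in $L^p\Hc^{s-\gamma,q}$. The first is covered by Lemma \ref{lem:high}. The same lemma bounds $\Af$ in $L^2\Hc^{s-\eps}\cap L^\infty\Hc^{s}\subset L^p\Hc^{s-\eps}$. By Lemma \ref{lem:local}, $\Pf$ maps $\Hc^{s-\eps}$ boundedly into $\Hc^{s-\gamma,q}$, which handles the second term. For the third, Lemma \ref{lem:local}, \eqref{eq:decay}, and \eqref{eq:Y} yield
\[
\|\Pf_-\Yf\|_{L^p(I_n)\Hc^{s-\gamma,q}}\lesssim\|\Pf_-\Yf(n)\|_{\Hc^{s+\eps}}+B_n\lesssim e^{-\omega n}\mathcal D+\sum_{k\leq n}e^{-\omega(n-k)}B_k.
\]
The right side is $O(\mathcal D)$ in $\ell^2\subset\ell^p$. This proves (ii).

We turn to (iii). Choose a left eigenvector of $\Lf|_\Uc$, with eigenvalue $\lambda$, and let $\ell$ be its composition with $\Qf$. Proposition \ref{prop:adj} provides $\Ff\in\mathcal T$ with $\ell_\infty(\Ff)=1$. Put
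\[
\ff_N=\frac1N\sum_{j=1}^Ne^{\lambda j}\Rf\Gf(-j)\Ff.
\]
The Fourier supports of the $\Gf(-j)\Ff$ have bounded overlap. Together with \eqref{eq:G}, this gives
\begin{equation}\label{eq:fN}
\|\ff_N\|_{\Hc^s}\lesssim N^{-\frac12},\qquad\|\ff_N\|_{\Hc^{s+\eps}}\lesssim e^{\eps N},\qquad\ell(\ff_N)\to1.
\end{equation}

Suppose that \eqref{eq:false} holds on a closed subspace $\mathcal Y$ of finite codimension. We may assume that $\mathcal Y\subset\ker\Pf$. The second component of a solution is obtained from the first by applying $\partial_\tau+\xi\cdot\nabla+\kappa$. Therefore $\gf\mapsto\|[\Sf(.)\gf]_1\|_{L^p(I_0)H^{s-\gamma,q}}$ is a norm on the finite dimensional space $\Uc$. For smooth $\ff\in\mathcal Y$ we conclude from \eqref{eq:decay} and Lemma \ref{lem:local} that
\[
|\ell(\ff)|=|\ell(\Sf(n)\Qf\ff)|\lesssim\|[\Sf(.)(\ff-\Pf_-\ff)]_1\|_{L^p(I_n)H^{s-\gamma,q}}\lesssim\|\ff\|_{\Hc^s}+e^{-\omega n}\|\ff\|_{\Hc^{s+\eps}}.
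\]
Letting $n\to\infty$ gives $|\ell(\ff)|\lesssim\|\ff\|_{\Hc^s}$. By density, $\mathcal Y$ has a finite dimensional complement consisting of smooth functions. The associated projections are bounded on $\Hc^s$, so the last estimate extends to all smooth $\ff$. This contradicts \eqref{eq:fN}.

Next, take $N=\lfloor\frac{\omega\tau}{2\eps}\rfloor$ with $\tau$ large. Then $\|\Sf(\tau)\Qf\ff_N\|_{\Hc^s}\gtrsim|\ell(\ff_N)|\gtrsim1$, while $\|\Sf(\tau)\Pf_-\ff_N\|_{\Hc^s}\lesssim e^{-\omega\tau/2}$. By \eqref{eq:fN}, $\|\Sf(\tau)(\I-\Pf)\|\gtrsim\sqrt\tau$. If the neutral modes are semisimple, then $\Sf$ is bounded on $\Uc$. In this case (ii) and the Cauchy--Schwarz inequality give $\|\nf(\tau)\|_{\Hc^s}\lesssim(1+\sqrt\tau)\|\ff\|_{\Hc^s}$ when $\hf=0$, and the matching upper bound follows.
\end{proof}

\begin{rem}\label{rem:radial}
Let $V$, $\ff$, and $\hf$ be radial, and let $(\tilde p,\tilde q)=(\infty,2)$. If we average $\Ef$ over rotations, all functions in the proof of (ii) are radial. The inhomogeneous free estimate follows from the homogeneous one by Minkowski's inequality. So (i) and (ii) hold for every $(p,q)\in[2,\infty]^2$ such that $\|e^{it|\nabla|}g\|_{L^pL^q}\lesssim\|g\|_{\dot H^\gamma}$ for radial $g$, and only radial modes matter. The value $q=\infty$ is allowed, because the multipliers that compare homogeneous, inhomogeneous, and dilated norms are convolutions with finite measures. For $d\geq3$ this includes the pairs $(p,\infty)$ with $2\leq p<\infty$, see \cite{FW}.
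\end{rem}

\begin{rem}\label{rem:counter}
Let $s<\frac d2$ and $V=\kappa(\kappa+1)$. By Lemma \ref{lem:const}, $\Uc$ consists of constants. Since $\Qf$ commutes with rotations, $\ell$ is rotation invariant, and we may replace $\Ff$ by its spherical average. The proof of (iii) then takes place in the radial subspace. Hence there is no bounded finite rank operator on $\Hc^s_{\rm rad}$ on whose kernel $\Sf$ is uniformly bounded.
\end{rem}

\section{Blowup stability}\label{sec:stab}
From now on, $d,m,s$ are as in Theorem \ref{thm:stab}, solutions are real valued, and $V=mc^{m-1}=(\kappa+1)(\kappa+2)$. The pair $(m_*,m_*)$ is admissible with $\gamma=s$. Also $m_*\geq m$, and the $L^{m_*}$ norm in spacetime is invariant under \eqref{eq:sim}, since $\kappa m_*=d+1$.

\begin{defi}\label{def:sol}
A \emph{solution} of \eqref{eq:nlw} in $\Gamma=\Gamma_{T,x_0}$ with $u[0]=(f,g)$ is a function that belongs to $L^{m_*}(\Gamma\cap\{t<T'\})$ for all $T'<T$ and satisfies, in $\Gamma$,
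\[
u(t)=\cos(t|\nabla|)f+\frac{\sin(t|\nabla|)}{|\nabla|}g+\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}(1_\Gamma u^m)(t')\,dt'.
\]
\end{defi}

Solutions are unique. Indeed, put $q_*=\frac{2(d+1)}{d-1}\leq m_*$, so that $\frac1{q_*'}=\frac1{q_*}+\frac{m-1}{m_*}$. Suppose that $u$ and $\tilde u$ agree up to time $t_1$. On $\Gamma\cap\{t_1<t<t_2\}$, estimate \eqref{eq:free} with $r=\frac12$ and H\"older's inequality give
\[
\|u-\tilde u\|_{L^{q_*}}\lesssim(\|u\|_{L^{m_*}}+\|\tilde u\|_{L^{m_*}})^{m-1}\|u-\tilde u\|_{L^{q_*}}.
\]
So they agree up to time $t_2$ if $t_2-t_1$ is small. In particular, a solution in $\Gamma_{T,x_0}$ with infinite $L^{m_*}$ norm has $T=T(x_0)$.

We work with the admissible pair $(m,q_0)$ and the regularity $r_0=s-\gamma$ given by
\[
\frac1{q_0}=\frac12-\frac2{m(d-1)},\qquad r_0=s-\frac{d+1}{m(d-1)}.
\]
Since $m\geq\frac{d+2}{d-2}$, these satisfy
\begin{equation}\label{eq:exp}
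0\leq s-1<r_0<\frac d{q_0},\qquad m\Big(\frac d{q_0}-r_0\Big)=m\kappa-1=\frac d2-(s-1).
\end{equation}
For $\mu\in\R$ we put $X^\mu(I)=L^m(I)H^{r_0+\mu,q_0}(\B)$.

\begin{lem}\label{lem:prod}
If $\eps$ is small enough, $|\mu_i|\leq2\eps$, and $\mu=\mu_1+\dots+\mu_m$, then
\[
\|g_1\cdots g_m\|_{H^{s-1+\mu}}\lesssim\prod_{i=1}^m\|g_i\|_{H^{r_0+\mu_i,q_0}},
\]
both on $\R^d$ and on $\B$.
\end{lem}
\begin{proof}
By extension it suffices to treat $\R^d$. Let $r=s-1+\mu$ and $\frac d{b_i}=\frac d{q_0}-r_0-\mu_i$. Then $H^{r_0+\mu_i,q_0}\subset L^{b_i}$, and $\sum_i\frac d{b_i}=\frac d2-r$ by \eqref{eq:exp}. If $r\leq0$, we use H\"older's inequality and the embedding $L^b\subset H^r$, where $\frac db=\frac d2-r$. If $r>0$, the fractional Leibniz rule \cite{GO} gives
\[
\|g_1\cdots g_m\|_{H^r}\lesssim\sum_i\|g_i\|_{H^{r,e_i}}\prod_{j\neq i}\|g_j\|_{L^{b_j}},\qquad\frac d{e_i}=\frac d{b_i}+r.
\]
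Since $r<r_0+\mu_i$, the Sobolev embedding $H^{r_0+\mu_i,q_0}\subset H^{r,e_i}$ finishes the proof.
\end{proof}

We fix such an $\eps$. The rough part of our solution will be the solution $z$ of \eqref{eq:nlw} with data $\vf$ alone. Abbreviate $\|\vf\|=\|\vf\|_{\Hc^s(\R^d)}$ and
\[
E_n=\sum_{j\geq0}e^{-\eps|n-j\log2|}\|\Delta_j\vf\|.
\]
By Schur's test, $\|E\|_{\ell^r}\lesssim\|\vf\|_{\mathcal B^s_r}$ for $1\leq r\leq\infty$.

\begin{lem}\label{lem:z}
If $\|\vf\|$ is small, then \eqref{eq:nlw} has a solution $z$ on $[0,2]\times\R^d$ with $z[0]=\vf$ and $\|z\|_{L^{m_*}}\lesssim\|\vf\|$. Let $\Zf$ and $\Zf^{\rm lin}$ be the transforms \eqref{eq:sim} of $z$ and of the free wave with data $\vf$, and let $Z$ and $Z^{\rm lin}$ be their first components. The following statements hold, with constants uniform in $T\in[\frac12,\frac32]$ and $x_0\in\R^d$.
\begin{enumerate}
\item[(a)] For admissible pairs, $\|\Zf\|_{L^p(\R_+)\Hc^{s-\gamma,q}}\lesssim\|\vf\|$. Also $\Zf(\tau)\to0$ in $\Hc^s$, and $T\mapsto Z\in X^0(I_n)$ is continuous.
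\item[(b)] $\|Z\|_{X^{-\eps}(I_n)}\lesssim E_n$ and $\|Z-Z^{\rm lin}\|_{X^{-\eps}(I_n)}\lesssim\|\vf\|^{m-1}E_n$.
\item[(c)] $\|Z\|_{X^{-\eps}(I_n)}\lesssim\|Z\|_{L^{m_*}(I_n\times\B)}^{\iota}\|\vf\|^{1-\iota}$, where $\iota=\frac\eps{r_0+d}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\mu\in\{-\eps,0,\eps\}$, let $\|y\|_\mu$ be the norm of $L^m([0,2])H^{r_0+\mu,q_0}(\R^d)$. By \eqref{eq:free} and Lemma \ref{lem:prod}, the contraction principle yields $z$ with $\|z\|_0+\|z\|_{L^{m_*}}\lesssim\|\vf\|$.

Let $Y$ be the first component of the transform of a function $y$. Since $0<r_0+\mu<\frac d{q_0}$, Sobolev's inequality controls the low frequencies on $\B$, and we get
\[
\|Y(\tau)\|_{H^{r_0+\mu,q_0}(\B)}\lesssim\||\nabla|^{r_0+\mu}Y(\tau)\|_{L^{q_0}(\R^d)}=\varrho^{\mu+\frac1m}\||\nabla|^{r_0+\mu}y(T-\varrho)\|_{L^{q_0}(\R^d)}.
\]
It follows that
\begin{equation}\label{eq:scale}
\|Y\|_{X^0(\R_+)}\lesssim\|y\|_0,\qquad\|Y\|_{X^\mu(I_n)}\lesssim e^{-\mu n}\|y\|_\mu.
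\end{equation}
Continuity in $T$ follows by approximating $z$ with test functions. Next, $\partial_\tau\Zf=\Lf_0\Zf+(0,Z^m)$, and the forcing is $O(\|\vf\|^m)$ in $L^1(\R_+)\Hc^s$. So the bound in (a) follows from Theorem \ref{thm:main}(i) and Lemma \ref{lem:const}(a). These also show that $\Sf_0$ is bounded on $\Hc^s$. As $\Sf_0$ decays on the dense subspace $\Hc^{s+\eps}$, it tends to zero strongly. Dominated convergence gives $\Zf(\tau)\to0$.

For (b), let $z_j$ solve the linear equation $(\partial_t^2-\Delta)z_j=z^{m-1}z_j$ with data $\Delta_j\vf$. Let $z_j^{\rm lin}$ be the free wave with the same data. By \eqref{eq:free} and Lemma \ref{lem:prod}, the Neumann series for this equation converges in all three norms, and
\[
\|z_j\|_\mu\lesssim2^{\mu j}\|\Delta_j\vf\|,\qquad\|z_j-z_j^{\rm lin}\|_\mu\lesssim\|\vf\|^{m-1}2^{\mu j}\|\Delta_j\vf\|.
\]
By linearity, $z=\sum_jz_j$. We apply \eqref{eq:scale} to the $j$-th term, with $\mu=\eps$ if $2^j\leq e^n$ and with $\mu=-\eps$ otherwise. This gives (b).

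For (c), interpolate $H^{r_0-\eps,q_0}(\B)$ between $H^{r_0,q_0}(\B)$ and $H^{-d,q_0}(\B)\supset L^1(\B)$, and use H\"older's inequality.
\end{proof}

We look for $\Psi$ in the form $\Zf+\Wf$. The remainder has to solve
\begin{equation}\label{eq:W}
\partial_\tau\Wf=\Lf_0\Wf+\big(0,(Z+W_1)^m-Z^m\big).
\end{equation}
We first solve this equation on a unit interval, in the smaller space $\Hc^{s+\eps}$. Put
\[
\zeta_n=\|Z\|_{X^{-\eps}(I_n)},\qquad\Kf_n=\int_{I_n}\Sf(n+1-\sigma)(0,VZ(\sigma))\,d\sigma.
\]

\begin{lem}\label{lem:step}
Suppose that $|a|+\|\ff\|_{\Hc^{s+\eps}}+\|Z\|_{X^0(I_n)}\leq\eta$ with $\eta$ small. Then \eqref{eq:W} has a solution $\Wf=\Psi_a+\Phi\in C(I_n,\Hc^{s+\eps})$ with $\Phi(n)=\ff$. It depends continuously on $(a,\ff,Z)$ in these norms, and it is even if $a=0$ and $\ff,Z$ are even. Moreover, $\|\Kf_n\|_{\Hc^{s+\eps}}\lesssim\zeta_n$ and, for admissible pairs,
\begin{align*}
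\|\Phi\|_{L^p(I_n)\Hc^{s+\eps-\gamma,q}}&\lesssim\|\ff\|_{\Hc^{s+\eps}}+\zeta_n,\\
\|\Phi(n+1)-\Sf(1)\ff-\Kf_n\|_{\Hc^{s+\eps}}&\lesssim\eta\,(\|\ff\|_{\Hc^{s+\eps}}+\zeta_n).
\end{align*}
\end{lem}
\begin{proof}
Let $\phi$ be the first component of $\Phi$. The equation reads $\partial_\tau\Phi=\Lf\Phi+(0,VZ+\mathcal N)$, where
\[
\mathcal N=(\psi_a+Z+\phi)^m-\psi_a^m-Z^m-V\phi-VZ.
\]
This is a linear combination of monomials $c^i(\psi_a-c)^kZ^j\phi^l$ of total degree $m$ with
\[
j+l\geq1,\qquad k+j+l\geq2,\qquad j\leq m-1.
\]
We estimate them by Lemma \ref{lem:prod} and H\"older's inequality in time. If $l\geq1$, we give the index $\eps$ to one factor $\phi$ and $0$ to all others. If $l=0$, there is a smooth factor, because $j\leq m-1$. We give it the index $2\eps$, one factor $Z$ the index $-\eps$, and all others $0$. The second choice also applies to $VZ=mc^{m-1}Z$. For $\|\phi\|_{X^\eps(I_n)}\lesssim\eta$ we obtain
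\[
\|VZ\|_{L^1(I_n)H^{s-1+\eps}}\lesssim\zeta_n,\qquad\|\mathcal N\|_{L^1(I_n)H^{s-1+\eps}}\lesssim\eta\,(\|\phi\|_{X^\eps(I_n)}+\zeta_n).
\]
By multilinearity, $\mathcal N$ is Lipschitz in $\phi\in X^\eps(I_n)$ with constant $O(\eta)$, and Lipschitz in $a$ and $Z\in X^0(I_n)$. All claims now follow from Lemma \ref{lem:local} with $r=s+\eps$ and the contraction principle in a ball of $X^\eps(I_n)$ of radius $O(\eta)$.
\end{proof}

\subsection{Variation of blowup time and Lorentz parameter}
The transform of $u^1[0]$ with $T=\beta$ is the constant $\wf_\beta=(c\beta^\kappa,c\kappa\beta^{\kappa+1})$. We have
\[
\wf_\beta=\Psi_0+c\kappa(\beta-1)\gf_*+O(|\beta-1|^2),\qquad\partial_{a_j}\Psi_a|_{a=0}=-c\kappa\,\xi_j\gf_*.
\]
By Lemma \ref{lem:const}(c), we can define functionals $b$ and $\ell=(\ell_1,\dots,\ell_d)$ on $\Hc^{s+\eps}$ by
\[
\Pf\ff=b(\ff)\gf_*,\qquad\Qf\ff=\sum_j\ell_j(\ff)\,\partial_{a_j}\Psi_a|_{a=0}.
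\]
They are real on real functions and satisfy $b\,\Sf(\tau)=e^\tau b$ and $\ell\,\Sf(\tau)=\ell$. The projection $\Qf$ commutes with $\xi\mapsto-\xi$ and its range consists of odd functions, so $\ell$ vanishes on even functions. The smooth map $\Theta(a)=\ell(\Psi_a)$ has $\Theta(0)=0$ and $D\Theta(0)=\mathrm{Id}$. It is therefore invertible near $0$.

\begin{prop}\label{prop:dyn}
There is a $\vartheta\in(0,1)$ such that the following holds for all small $\delta>0$. Let $Z^\beta$, $\beta\in[\frac12,\frac32]$, be functions such that, for each $n$, the map $\beta\mapsto Z^\beta\in X^0(I_n)$ is continuous and bounded by $\delta$. Assume either that $\sum_n\|Z^\beta\|_{X^{-\eps}(I_n)}\leq\delta$ for all $\beta$, or that all $Z^\beta$ are even.

Then, for some $\beta$, equation \eqref{eq:W} with $Z=Z^\beta$ and $\Wf(0)=\wf_\beta$ has a solution $\Wf\in C(\R_+,\Hc^{s+\eps})$. Put $\bar\zeta_n=\sum_k\vartheta^{|n-k|}\zeta_k$. We have $|\beta-1|\lesssim\bar\zeta_0$, and there are $a_n\in\R^d$ with $a_0=0$ such that, for admissible pairs,
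\begin{gather}
\|\Wf-\Psi_{a_n}\|_{L^p(I_n)\Hc^{s+\eps-\gamma,q}}+|a_{n+1}-a_n|\lesssim\bar\zeta_n,\label{eq:dyn1}\\
\Big|a_{n+1}-a_n-\int_{I_n}\ell(0,VZ(\tau))\,d\tau\Big|\lesssim\sqrt\delta\,\bar\zeta_n.\label{eq:dyn2}
\end{gather}
In the even case, $a_n=0$ for all $n$.
\end{prop}
\begin{proof}
\emph{Step 1: the discrete system.} As long as $\Wf(n)$ is defined and close to $\Psi_0$, put
\[
a_n=\Theta^{-1}(\ell(\Wf(n))),\qquad\Phi_n=\Wf(n)-\Psi_{a_n},\qquad b_n=b(\Phi_n),\qquad y_n=\|\Phi_n\|_{\Hc^{s+\eps}}.
\]
Then $\Qf\Phi_n=0$ and $a_0=0$. Call $n$ \emph{good} if $|a_n|+y_n\leq\sqrt\delta$. For good $n$, Lemma \ref{lem:step} continues $\Wf$ to $I_n$, and
\[
\Wf(n+1)=\Psi_{a_n}+\Sf(1)\Phi_n+\Kf_n+O\big(\sqrt\delta(y_n+\zeta_n)\big).
\]
We apply $\ell$ and use $\ell(\Sf(1)\Phi_n)=0$ and $D\Theta=\mathrm{Id}+O(\sqrt\delta)$. This gives
\begin{align}
a_{n+1}-a_n&=\ell(\Kf_n)+O\big(\sqrt\delta(y_n+\zeta_n)\big),\label{eq:a}\\
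\Phi_{n+1}&=\Sf(1)\Phi_n+O\big(\zeta_n+\sqrt\delta\,y_n\big).\label{eq:Phi}
\end{align}
In the even case $\Wf$ stays even, so $a_n=0$. In both cases there is a fixed $C_1\geq1$ such that
\begin{equation}\label{eq:b}
|b_{n+1}-e\,b_n|\leq C_1\delta\qquad\text{for good }n.
\end{equation}

Suppose that $0,\dots,N-1$ are good. In \eqref{eq:Phi} we iterate $\Pf_-\Phi_n$ forward from $0$ and $b_n$ backward from $N$. With $\theta=e^{-\min\{\omega,1\}}$ we obtain, for $n\leq N$,
\[
y_n\lesssim\theta^n\|\Pf_-\Phi_0\|_{\Hc^{s+\eps}}+\theta^{N-n}|b_N|+\sum_{k<N}\theta^{|n-k|}(\zeta_k+\sqrt\delta\,y_k).
\]
Let $\vartheta=\sqrt\theta$. Multiply by $\vartheta^{|j-n|}$, sum over $n\leq N$, and use $\sum_n\vartheta^{|j-n|}\theta^{|n-k|}\lesssim\vartheta^{|j-k|}$. For small $\delta$ the terms with $y_k$ can be absorbed. Since $\Pf_-\Phi_0=O(|\beta-1|^2)$, we arrive at
\begin{equation}\label{eq:y}
y_j\lesssim\vartheta^j|\beta-1|^2+\vartheta^{N-j}|b_N|+\bar\zeta_j,\qquad0\leq j\leq N.
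\end{equation}

\emph{Step 2: the choice of $\beta$.} Put $K=4C_1$. The function $\beta\mapsto b_0$ is smooth, vanishes at $1$, and has derivative $c\kappa>0$ there. Let $J$ be the compact interval around $1$ on which it increases from $-K\delta$ to $K\delta$. For $\beta\in J$, let $N(\beta)\leq\infty$ be the first index with $|b_N|\geq K\delta$.

We claim that every finite $n\leq N(\beta)$ is good. This is clear for $n=0$. If it holds for all smaller indices, then $|b_n|\lesssim\delta$ by \eqref{eq:b}. Hence $y_n\lesssim\delta$ by \eqref{eq:y} with $N=n$. In the summable case, \eqref{eq:y} also gives $\sum_{j\leq n}y_j\lesssim\delta$, and then $|a_n|\lesssim\delta$ by \eqref{eq:a}. In the even case $a_n=0$. The constants do not depend on $n$, so the claim follows for small $\delta$.

Let $J_\pm$ be the set of $\beta\in J$ with $N(\beta)<\infty$ and $\pm b_{N(\beta)}>0$. These sets are disjoint, and each contains an endpoint of $J$. They are also open in $J$. To see this, let $\beta\in J_\pm$ and $N=N(\beta)$. For nearby $\beta'$, continuity gives $N(\beta')\geq N$ and $\pm b_N(\beta')>K\delta/2$. Either $N(\beta')=N$, or \eqref{eq:b} yields $\pm b_{N+1}(\beta')>(\frac e2-\frac14)K\delta>K\delta$. In both cases $\beta'\in J_\pm$. Since $J$ is connected, some $\beta\in J$ has $N(\beta)=\infty$.

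\emph{Step 3: the bounds.} For this $\beta$ we let $N\to\infty$ in \eqref{eq:y}. The case $j=0$ gives $|\beta-1|\lesssim y_0\lesssim|\beta-1|^2+\bar\zeta_0$, and so $|\beta-1|\lesssim\bar\zeta_0$. Since $\vartheta^j\bar\zeta_0\leq\bar\zeta_j$, we get $y_j\lesssim\bar\zeta_j$ for all $j$. Finally, $\ell(\Kf_n)=\int_{I_n}\ell(0,VZ)\,d\tau$. Thus \eqref{eq:dyn1} and \eqref{eq:dyn2} follow from Lemma \ref{lem:step} and \eqref{eq:a}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Constants may now depend on $\alpha$. We assume the hypotheses with $M=1$ and prove the conclusions up to constant factors. The theorem follows after rescaling $\delta$ and choosing $M$ large.

For fixed $x_0$, let $Z^\beta$ be the function $Z$ of Lemma \ref{lem:z} with $T=\beta$. We check that Proposition \ref{prop:dyn} applies, with a multiple of $\delta$ in place of $\delta$. Continuity and smallness in $X^0(I_n)$ hold by Lemma \ref{lem:z}(a). In case (ii), the functions $Z^\beta$ are even and $\|\zeta\|_{\ell^2}\lesssim\delta$ by Lemma \ref{lem:z}(b). In case (iii), the same lemma gives $\|\zeta\|_{\ell^1}\lesssim\delta$.

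In case (i), define a measure on $\R^d$ by $\mathfrak m(A)=\int_0^2\int_A|z|^{m_*}dx\,dt$, and let
\[
\mathcal E=\big\{x_0:\ \mathfrak m(B(x_0,r))>\delta^{m_*}r^\alpha\text{ for some }r\in(0,2]\big\}.
\]
By Vitali's covering lemma, there are disjoint balls $B(x_i,r_i)$ with this property whose fivefold enlargements cover $\mathcal E$. They satisfy
\[
\sum_i(5r_i)^\alpha\leq5^\alpha\delta^{-m_*}\mathfrak m(\R^d)\lesssim(\|\vf\|/\delta)^{m_*}.
\]
Let $x_0\notin\mathcal E$. For every $T\in[\frac12,\frac32]$, the part of the cone where $\tau\in I_n$ lies in $[0,2]\times B(x_0,2e^{-n})$. Hence $\|Z\|_{L^{m_*}(I_n\times\B)}\lesssim\delta e^{-\alpha n/m_*}$, and Lemma \ref{lem:z}(c) gives $\zeta_n\lesssim\delta e^{-\iota\alpha n/m_*}$.

In each case, let $T$ be the value of $\beta$ given by Proposition \ref{prop:dyn} and set $\Psi=\Zf+\Wf$. Then $|T-1|\lesssim\delta$. The function $\Psi$ solves $\partial_\tau\Psi=\Lf_0\Psi+(0,[\Psi]_1^m)$ with the prescribed data, and $[\Psi]_1\in L^{m_*}(I_n\times\B)$ for all $n$. So it is the transform of a solution in $\Gamma_{T,x_0}$. The sequence $a_n$ converges to some $a$ with $|a|\lesssim\delta$, by \eqref{eq:dyn1} in cases (i) and (iii), and trivially in case (ii). Moreover,
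\begin{equation}\label{eq:last}
\|\Wf-\Psi_a\|_{L^p(I_n)\Hc^{s-\gamma,q}}\lesssim\bar\zeta_n+|a_n-a|.
\end{equation}
The right side is $O(\delta)$ and tends to zero. With $(p,q)=(\infty,2)$ and Lemma \ref{lem:z}(a), we see that $\Psi(\tau)-\Psi_a$ is $O(\delta)$ in $\Hc^s$ and tends to zero. In particular $[\Psi]_1\notin L^{m_*}(\R_+\times\B)$, so $T=T(x_0)$. This proves stability in all three cases.

In case (i), the right side of \eqref{eq:last} decays exponentially. In case (ii), it equals $\bar\zeta_n$. In both cases it is $O(\delta)$ in $\ell^2\subset\ell^p$. Together with Lemma \ref{lem:z}(a), this gives \eqref{eq:nlstr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:instab}]
We apply Proposition \ref{prop:adj} to $\ell_1$ with $\lambda=0$. After taking a real or imaginary part and normalising, we obtain a real $\Ff\in\mathcal T$ with $\ell_1(\Rf\Gf(-\tau)\Ff)\to1$. For small $\eta>0$ put
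\[
\tilde\vf_N=\frac\eta N\sum_{j=1}^N\Gf(-j)\Ff.
\]
Then $\ell_1(\Rf\tilde\vf_N)\to\eta$. Each $\Delta_k\tilde\vf_N$ has norm $O(\eta/N)$, and only $O(N)$ of them are nonzero. Thus $\|\tilde\vf_N\|_{\mathcal B^s_r}\lesssim\eta N^{\frac1r-1}$ for $1\leq r\leq\infty$.

Let $\Zf$ be given by Lemma \ref{lem:z} for the data $\tilde\vf_N$ and $(T,x_0)=(1,0)$. Then $\|\zeta\|_{\ell^1}\lesssim\eta$ and $\|\zeta\|_{\ell^\infty}\lesssim\eta/N$. This time we apply Proposition \ref{prop:dyn} to the constant family $Z^\beta=Z$, with $\delta\simeq\eta$. It provides $\Wf$ and a parameter $\beta_N$ with $|\beta_N-1|\lesssim\eta/N$. Choose a real $\chi_0\in C_c^\infty(\R^d)$ that equals $1$ on $\B$, and set
\[
\vf_N=\tilde\vf_N+\chi_0\,(\wf_{\beta_N}-\wf_1).
\]
Then $\vf_N\to0$ in $\mathcal B^s_r$ for every $r>1$. As in the previous proof, $\Psi=\Zf+\Wf$ is the transform of the solution in $\Gamma_{1,0}$ with data $u^1[0]+\vf_N$. It converges to some $\Psi_{a^{(N)}}$, and $T(0)=1$.

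It remains to compute $a^{(N)}$. We sum \eqref{eq:dyn2} over $n$ and use Lemma \ref{lem:z}(b) to replace $Z$ by $Z^{\rm lin}$, at the cost of $O(\eta^m)$. This yields
\[
a^{(N)}=\int_0^\infty\ell\big(\Lf'\Sf_0(\tau)\Rf\tilde\vf_N\big)\,d\tau+O(\eta^{3/2}),
\]
uniformly in $N$. Since $\ell\Lf=0$, the integrand equals $-\partial_\tau\ell(\Sf_0(\tau)\Rf\tilde\vf_N)$. Also $\Sf_0(\tau)\Rf\tilde\vf_N\to0$ in $\Hc^{s+\eps}$. Therefore
\[
a^{(N)}=\ell(\Rf\tilde\vf_N)+O(\eta^{3/2}).
\]
We fix $\eta$ so small that the error is at most $\eta/4$. Then $|a^{(N)}|\geq\delta_*:=\eta/2$ for all large $N$, and we discard the remaining indices.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bri} B.~Bringmann, \emph{Stable blowup for the focusing energy critical nonlinear wave equation under random perturbations}, arXiv:2002.07352.
\bibitem{BPST} N.~Burq, F.~Planchon, J.~Stalker, and A.~S.~Tahvildar-Zadeh, \emph{Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential}, J. Funct. Anal. 203 (2003).
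\bibitem{Don17} R.~Donninger, \emph{Strichartz estimates in similarity coordinates and stable blowup for the critical wave equation}, Duke Math. J. 166 (2017).
\bibitem{DM} R.~Donninger and F.~Moscatelli, \emph{Blowup stability of wave maps without symmetry}, arXiv:2601.19516.
\bibitem{DR} R.~Donninger and Z.~Rao, \emph{Blowup stability at optimal regularity for the critical wave equation}, Adv. Math. 370 (2020).
\bibitem{DS} R.~Donninger and B.~Sch\"orkhuber, \emph{On blowup in supercritical wave equations}, Comm. Math. Phys. 346 (2016).
\bibitem{DW1} R.~Donninger and D.~Wallauch, \emph{Optimal blowup stability for supercritical wave maps}, arXiv:2201.11419.
\bibitem{DW2} R.~Donninger and D.~Wallauch, \emph{Optimal blowup stability for three-dimensional wave maps}, Anal. PDE 18 (2025).
\bibitem{EN} K.-J.~Engel and R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.
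\bibitem{FW} D.~Fang and C.~Wang, \emph{Some remarks on Strichartz estimates for homogeneous wave equation}, Nonlinear Anal. 65 (2006).
\bibitem{GV} J.~Ginibre and G.~Velo, \emph{Generalized Strichartz inequalities for the wave equation}, J. Funct. Anal. 133 (1995).
\bibitem{GO} L.~Grafakos and S.~Oh, \emph{The Kato--Ponce inequality}, Comm. Partial Differential Equations 39 (2014).
\bibitem{KL} I.~Kadar and W.~Li, \emph{Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations}, arXiv:2602.02715.
\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{Li} Z.~Li, \emph{On stability of self-similar blowup for mass supercritical NLS}, arXiv:2304.02078.
\bibitem{LS} H.~Lindblad and C.~D.~Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995).
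\bibitem{Maz} R.~Mazzeo, \emph{Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds}, Amer. J. Math. 113 (1991).
\bibitem{MZ} F.~Merle and H.~Zaag, \emph{On the stability of the notion of non-characteristic point and blow-up profile for semilinear wave equations}, Comm. Math. Phys. 333 (2015).
\bibitem{Ost} M.~Ostermann, \emph{Stable blowup for focusing semilinear wave equations in all dimensions}, arXiv:2304.08187.
\bibitem{RS} I.~Rodnianski and W.~Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004).
\bibitem{Ry} V.~S.~Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. 60 (1999).
\bibitem{SSW} A.~Sanwal, B.~Sch\"orkhuber, and D.~Wallauch, \emph{Stability of global self-similar solutions to the cubic wave equation and the wave maps equation}, arXiv:2607.02493.
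\bibitem{Tao} T.~Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001).
\bibitem{Wal22} D.~Wallauch, \emph{Strichartz estimates and blowup stability for energy critical nonlinear wave equations}, arXiv:2204.03388.
\bibitem{Wal24} D.~Wallauch, \emph{On Strichartz estimates and optimal blowup stability of supercritical wave equations}, arXiv:2411.15939 (November 2024).
\end{thebibliography}
\end{document}
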